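\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tm}{\mathbb T^m}
\newcommand{\Tmp}{\mathbb T^m_\pm}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Id}{Id}

\newtheorem{thm}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{quoted}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Smooth arithmeticity]{Smooth arithmeticity of maximal rank\\ positive entropy actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
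Consider a $C^r$ action, $r>1$, of $\Z^{m-1}$, $m\ge3$, on a closed $m$-manifold, with an ergodic measure of positive entropy whose Lyapunov exponents are in general position. Katok and Rodriguez Hertz showed that, up to a finite permutation, it is measurably isomorphic to an affine action on the torus or on its quotient by $\pm\Id$. We prove that the isomorphism is a diffeomorphism, of class $C^s$ for every $s<r$, between an open subset of the manifold and the complement of a finite set in the model. As a consequence, the Franks semiconjugacy of an action with Cartan homotopy data is a diffeomorphism away from finitely many fibers. We also obtain smooth models for measure-preserving positive entropy actions of lattices in $SL(m,\R)$ on $m$-manifolds.
\end{abstract}
\maketitle

\section*{Introduction}

Throughout the paper $M$ is a closed manifold of dimension $m\ge3$, and $\alpha$ is an action of $\Z^{m-1}$ on $M$ by $C^r$ diffeomorphisms, $1<r\le\infty$. Let $\mu$ be an ergodic invariant probability measure. In the terminology of \cite{KRH}, the pair $(\alpha,\mu)$ is a \emph{maximal rank positive entropy action} if
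\begin{enumerate}
\item any $m-1$ of its $m$ Lyapunov exponents are linearly independent, and
\item $h_\mu(\alpha(a))>0$ for some $a\in\Z^{m-1}$.
\end{enumerate}
The basic examples are the \emph{linear Cartan actions}, that is, actions of $\Z^{m-1}$ by automorphisms of $\Tm$ in which every non-zero element is ergodic. They have affine versions, and they descend to $\Tmp=\Tm/\{\pm\Id\}$. Blowing up finitely many periodic orbits, as Katok and Lewis did \cite{KL}, gives examples on other manifolds which are not uniformly hyperbolic.

Kalinin, Katok and Rodriguez Hertz \cite{KKRH} proved that $\mu$ is always absolutely continuous. Katok and Rodriguez Hertz \cite{KRH} then constructed, up to a finite permutation, a measurable isomorphism $h$ with an affine Cartan action on $\Tm$ or $\Tmp$. Their map is smooth on almost every stable manifold and Whitney smooth on sets of large measure, and it extends to a continuous semiconjugacy on an open set. These properties leave room for a dense set of non-trivial fibers, and for $h$ not to be $C^1$ on any open set.

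We show that neither occurs. After finitely many periodic orbits are removed from the model, $h^{-1}$ is a smooth open embedding. The Katok--Lewis examples show that the removal is necessary.

For abelian groups, global smooth conjugacy has been obtained under uniform hyperbolicity, notably for actions with an Anosov element on tori and nilmanifolds \cite{RH,RHW}. The measurable theorem of \cite{KRH} was extended to $\R^k$ actions by Uzman \cite{U} and to lattices by Brown and Lee \cite{BL}. Conjugacies on open sets without uniform hyperbolicity are known for \emph{real-analytic} actions of higher rank \emph{lattices}: see \cite{KRH2}, and the recent work of Rodriguez Hertz and Wang \cite{RHW2,RHW3}. The conjugacies in \cite{KRH2,RHW2} are built from analytic linearizing charts, which are not available in our setting.

We take the results of \cite{KRH} as our starting point. The other substantial input is the rigidity of positive entropy measures for linear actions \cite{KS,EL}.

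\section{Formulation of results}

\subsection{The smooth arithmeticity theorem}
We say that a map is $C^{r-}$ if it is $C^s$ for every $s<r$. In particular $C^{\infty-}=C^\infty$. Haar measure on $\Tm$ or $\Tmp$ is denoted by $\lambda$.

\begin{thm}\label{main}
Let $(\alpha,\mu)$ be a $C^r$ maximal rank positive entropy action, $1<r\le\infty$, on a closed manifold $M$ of dimension $m\ge3$. Then there are
\begin{itemize}
\item disjoint open sets $O_1,\dots,O_n\subset M$, each of measure $1/n$, which are permuted transitively by $\alpha$, with common stabilizer $\Gamma$;
\item an affine Cartan action $\alpha_0$ of $\Gamma$ on $L=\Tm$ or $L=\Tmp$;
\item a finite $\alpha_0$-invariant set $F\subset L$ containing the singular points of $L$;
\item maps $h_i:O_i\to L\setminus F$, $i=1,\dots,n$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item Each $h_i$ is a $C^{r-}$ diffeomorphism of $O_i$ onto $L\setminus F$.
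\item $h_i\circ\alpha(a)=\alpha_0(a)\circ h_i$ for $a\in\Gamma$, and $(h_i)_*(n\mu|_{O_i})=\lambda$.
\item The map $h_i^{-1}$ has no limit at any non-singular point of $F$.
\end{enumerate}
\end{thm}

\begin{rem}
The maps $h_i$ agree almost everywhere with those of \cite[Theorem 1]{KRH}. By (1) and (3), at a non-singular point of $L$ the map $h_i^{-1}$ is either a smooth local diffeomorphism or discontinuous.
\end{rem}

\begin{rem}
The paper \cite{KRH} also allows non-compact manifolds with uniform bounds on derivatives. We do not treat that case. Nor do we address the endpoint regularity $C^r$ for finite $r$, or real-analytic regularity.
\end{rem}

\subsection{Corollaries}
The first corollary is immediate from Theorem~\ref{main} and Poincar\'e recurrence.

\begin{coro}
On the open set $O=\bigcup O_i$ the measure $\mu$ has a positive $C^{(r-1)-}$ density, and its Lyapunov foliations extend to $C^{r-}$ foliations. Every ergodic invariant measure carried by $O$ has the same Lyapunov exponents as $\mu$. If $\alpha$ preserves a volume, then $\mu$ is the normalized restriction of that volume to $O$.
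\end{coro}

An action on the torus whose elements are homotopic to those of a linear Cartan action is semiconjugate to it, by a theorem of Franks. The semiconjugacy is almost everywhere bijective with respect to an absolutely continuous invariant measure \cite{KK,KRH1}. We can now describe it completely outside finitely many fibers.

\begin{coro}\label{franks}
Let $M$ be homeomorphic to $\Tm$, and let $g:M\to\Tm$ be a homotopy equivalence which semiconjugates a $C^r$ action $\alpha$, $r>1$, to a linear Cartan action $\alpha'$. Then the set $F'$ of points with more than one preimage is finite, and $g$ is a $C^{r-}$ diffeomorphism of $M\setminus g^{-1}(F')$ onto $\Tm\setminus F'$. In particular, a topological conjugacy between a $C^r$ action and a linear Cartan action is a $C^{r-}$ diffeomorphism.
\end{coro}

\begin{proof}
Lift $\lambda$ to an ergodic invariant measure $\mu$. Then $h_\mu(\alpha(a))\ge c\|a\|$, so by Ruelle's inequality some exponent is positive at each non-zero vector of $\R^{m-1}$. Hence no $m-1$ exponents have a common kernel, and Theorem~\ref{main} applies.

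Lift $h_1^{-1}$ to a map $\tilde\phi$ from the simply connected set $\R^m\setminus\tilde F$ to the universal cover $\tilde M$, and lift $g$ to $\tilde g$. Then $\tilde g\tilde\phi(x)=Bx+w(x)$ with $B$ linear and $w$ periodic. The distribution of $w$ is a probability measure on $\R^m$ invariant under a hyperbolic affine map, so $w$ is constant. Since $g_*\mu=\lambda$, the map $B$ is invertible. Thus $L$ is a torus and $\tilde\phi$ is an open embedding.

Take small balls $B_p$ of equal radius about the points $p\in\tilde F$, and let $D_p\subset\tilde M$ be the compact region bounded by $\tilde\phi(\partial B_p)$. The image of the exterior of $B_p$ is connected and unbounded, so it lies outside $D_p$. The image of $B_p\setminus\{p\}$ therefore lies inside, and the $D_p$ are disjoint. The union of the image of $\tilde\phi$ and all the $D_p$ is open, and by periodicity it is closed. So the complement of the image is the disjoint union of compact sets $C_p\subset D_p$, which do not change when the balls shrink.

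The set $C_p$ is invariant under a lift of an element $\alpha(a)$, $a\ne0$. Hence $\tilde g(C_p)$ is a bounded invariant set of a hyperbolic affine map, and it reduces to the fixed point $Bp+w$. Away from these points $\tilde g$ has the inverse $y\mapsto\tilde\phi(B^{-1}(y-w))$. The sets $C_p$ are not single points, by Theorem~\ref{main}(3). Finally, the fibers of $\tilde g$ project bijectively to those of $g$, because $g$ is an isomorphism on fundamental groups.
\end{proof}

Now let a lattice $\Delta\subset SL(m,\R)$ act on $M$ by $C^r$ diffeomorphisms, $r>1$, preserving an ergodic measure $\nu$ for which some element has positive entropy. Brown and Lee \cite[Theorem 1.4]{BL} find a finite index subgroup $\Delta'$, a normalized restriction $\nu_0$ of $\nu$ to a $\Delta'$-invariant set, and a measurable isomorphism $g:(L',\lambda)\to(M,\nu_0)$, where $L'=\Tm$ or $\Tmp$. It is equivariant for a homomorphism of $\Delta'$ onto a finite index subgroup of $SL(m,\Z)$.

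\begin{coro}
The map $g$ agrees almost everywhere with a $C^{r-}$ diffeomorphism from the complement of a finite invariant subset of $L'$ onto an open subset of $M$.
\end{coro}

\begin{proof}
By the normal subgroup theorem we may assume, after passing to finite index, that the homomorphism is injective. Then $\Delta'$ contains a copy of $\Z^{m-1}$ acting on $\Tm$ as a linear Cartan action. As in the previous proof, Theorem~\ref{main} applies to this subgroup and $\nu_0$. Let $\phi:T\to M$ be $h_1^{-1}$ lifted to the torus $T$ covering $L$. Put $\psi=g^{-1}\phi$, and let $\pi':\Tm\to L'$ be the projection.

The set $\{(x,y)\in T\times\Tm:\psi(x)=\pi'(y)\}$ carries an ergodic joining of the Haar measures, for a finite index subgroup. The product action has no virtually cyclic factors. By \cite[Theorem 1.3]{EL}, an ergodic component of the joining for a further finite index subgroup is invariant under translations by a closed invariant subgroup $G$, and has zero entropy modulo $G$. Its marginals are Haar, so the identity component $G^0$ projects onto both factors.

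For a typical $(x,y)$ we have $\psi(x+u)=\pi'(y+v)$ for almost every $(u,v)\in G^0$. If $(0,v_0)\in G^0$, then $\pi'(z+v_0)=\pi'(z)$ for almost every $z$, so $v_0=0$. Thus $G^0$ is a graph, and $\phi=g\circ\pi'\circ B$ for an affine covering $B$. So $g$ is almost everywhere equal to a local $C^{r-}$ diffeomorphism outside a finite set, and the smallest such set is invariant. A local diffeomorphism which is injective almost everywhere is injective.
\end{proof}

\subsection{Plan of the proof}
We study $\phi=h^{-1}$ as a map on the torus. In Section~\ref{s:start} we show that it is continuous at almost every point. This makes the norm of $D\alpha$ an upper semicontinuous subadditive cocycle over the \emph{linear} action.

Section~\ref{s:growth} is the core of the paper. In a singular direction where the model expands like $e^s$, a Katok--Lewis blow-up expands like $e^{2s}$. We prove that the growth is at most $e^{\gamma s}$, with $\gamma<2$, for all orbit segments that begin and end away from a certain finite set. The difficulty is that zero entropy measures of the linear action are not classified, and long periodic orbits are not known to equidistribute. We get around it with the difference argument of Furstenberg \cite{F}: when two nearby orbits separate, their difference equidistributes, and so one of the two often looks generic. This improves any valid exponent $\gamma$ by a definite amount, at the price of discarding finitely many periodic orbits.

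In Section~\ref{s:C1} the inequality $\gamma<2$ gives H\"older continuity of $\phi$, and then differentiability. Higher derivatives are treated in Section~\ref{s:end}.

\section{The measurable conjugacy}\label{s:start}

\subsection{Results that we use}
References to \cite{KRH} follow the numbering of its arXiv version.

\begin{quoted}[{\cite[Theorems 1 and 2, and the last lemma of Section 3]{KRH}}]
For a maximal rank positive entropy action, $\mu$ is the average of mutually singular measures $\mu_1,\dots,\mu_n$ which are permuted transitively. There is a measurable isomorphism $h:(M,\mu_1)\to(L,\lambda)$, $L=\Tm$ or $\Tmp$, conjugating the action of their stabilizer $\Gamma$ to an affine Cartan action, such that:
\begin{enumerate}
\item[(a)] for each element of $\Gamma$, the map $h$ sends almost every global stable manifold onto the corresponding stable plane by a $C^{r-}$ diffeomorphism;
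\item[(b)] $h$ agrees almost everywhere with a continuous map $\tilde h$ defined on an open $\Gamma$-invariant set of full $\mu_1$-measure.
\end{enumerate}
\end{quoted}

We pass to a finite index subgroup $A\subset\Gamma$ which lifts to an action by automorphisms, with positive eigenvalues, of the torus $T=\R^m/\Lambda$ covering $L$. We use coordinates in an eigenbasis $e_1,\dots,e_m$, with the maximum norm. Then $A$ becomes a lattice in
\[
V=\{t\in\R^m:\ t_1+\dots+t_m=0\},\qquad\text{acting on $\R^m$ by}\quad tx=(e^{t_1}x_1,\dots,e^{t_m}x_m).
\]
No finite index subgroup of $A$ preserves a proper non-zero rational subspace, since such a subspace would be a coordinate subspace on which all determinants are $1$. It follows that $a\mapsto a_j$ is injective on $A$, and that the linear flow on $T$ in the direction $e_j$ is uniquely ergodic. The next result therefore applies.

\begin{quoted}[{\cite{KS}, \cite[Theorem 1.2]{EL}}]
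An ergodic $A$-invariant probability measure on $T$ for which some element has positive entropy is equal to $\lambda$.
\end{quoted}

Let $\pi$ be the projection to $L$, and put $\phi=h^{-1}\circ\pi$. We regard $\phi$ as a map on $T$ or on $\R^m$. It satisfies $\phi(ax)=\alpha(a)\phi(x)$. Let $F_0\subset T$ be the set of $2$-torsion points if $L=\Tmp$, and the empty set otherwise.

A \emph{$j$-hyperplane} is a set $\{x_j=c\}\subset\R^m$, and a \emph{box} is a product of $m$ intervals. Any $a$ with $a_i<0$ for all $i\neq j$ contracts the $j$-hyperplanes. So by (a), on almost every $j$-hyperplane $\phi$ agrees almost everywhere with a $C^{r-}$ diffeomorphism onto a stable manifold. We always use this version of $\phi$ on the hyperplane. By Fubini's theorem and continuity, the versions on almost every pair of hyperplanes agree along the intersection. The points, hyperplanes and boxes on which we evaluate $\phi$ will be chosen from sets of positive measure, so we tacitly avoid such null sets.

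Almost every stable manifold lies in the domain of $\tilde h$, because its points are asymptotic to an orbit that returns to a compact part of this invariant open set. Hence
\begin{equation}\label{inj}
\tilde h\circ\phi=\pi\quad\text{at \emph{every} point of almost every $j$-hyperplane.}
\end{equation}

We embed $M$ in a Euclidean space and extend each $\alpha(a)$ to a tubular neighborhood by composing it with the nearest point projection. Derivatives at different points can then be subtracted. Fix $0<\theta<\min(1,r-1)$. A constant is \emph{absolute} if it depends only on the data fixed so far. Numbered constants $C_0,C_1,\dots$ are absolute, while $C$ and $c$ may change from line to line.

\subsection{The frame and typical hyperplanes}
The vectors $X_i=\partial_i\phi$ are defined almost everywhere, and
\begin{equation}\label{frame}
D\alpha(a)X_i(x)=e^{a_i}X_i(ax).
\end{equation}
Any $m-1$ of them are independent by (a). In a relation $X_1=\sum_{i>1}c_iX_i$ we would have $c_i(ax)=e^{a_i-a_1}c_i(x)$, so all $c_i$ would vanish by recurrence. Thus $P=(X_1,\dots,X_m)$ is a frame. Let $J$ be its volume, and let $\omega_1,\dots,\omega_m$ be the dual frame, extended by zero on the normal space of $M$.

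\begin{lem}\label{jac}
On almost every $j$-hyperplane, $\log J$ agrees almost everywhere with a locally $\theta$-H\"older function.
\end{lem}

\begin{proof}
Let $a$ contract the $j$-hyperplanes, and let $q(x)$ be the logarithm of the Jacobian of $\alpha(a)$ at $\phi(x)$. By \eqref{frame}, $q=\log J\circ a-\log J$. Almost any two points $x,y$ of a typical hyperplane return simultaneously, infinitely often, to a compact set of measure greater than $1/2$ on which $\log J$ is continuous. Therefore
\[
\log J(x)-\log J(y)=\sum_{k\ge0}\bigl(q((ka)y)-q((ka)x)\bigr).
\]
On a compact part of a stable manifold the Lipschitz constant of $\alpha(ka)$ decays exponentially. So the sum is locally $O(\|x-y\|^\theta)$.
\end{proof}

We say that a property holds at \emph{most} points of a segment or a box if it fails on a proportion at most $2^{-m-10}m^{-2}$. We keep the word when up to $4m^2$ such properties are imposed together. The exceptional proportion is then still less than $2^{-m-2}$.

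\begin{lem}\label{luzin}
Let $N:T\to[0,\infty]$ be a Borel function which is locally bounded on almost every $j$-hyperplane. For each $\ell>0$ there is $K$ such that $N\le K$ at most points of \emph{every} segment of length at least $\ell$ parallel to $e_j$. The same holds for every box whose $j$-th side is at least $\ell$.
\end{lem}

\begin{proof}
It suffices to treat segments of length between $\ell$ and $2\ell$. By periodicity they may be placed in one fixed cube. The supremum of $N$ over the slice $x_j=c$ of that cube is an almost everywhere finite measurable function of $c$, so it exceeds a large $K$ only on a set of small measure.
\end{proof}

Let $N_j(x)$ be the sum of the $C^{1+\theta}$ norm of $\phi$ and the suprema of $J$ and $J^{-1}$, all taken on the unit ball about $x$ in its $j$-hyperplane. Lemma~\ref{luzin} applies to $N_j$.

\begin{lem}\label{tame}
For $n\ge1$, we have $N_j\le e^{C_0n}$ at most points of every segment of length at least $e^{-n}$ parallel to $e_j$. If this inequality holds at $y$ for two different indices $j$, then $\|P(y)^{\pm1}\|\le e^{C_1n}$.
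\end{lem}

\begin{proof}
Choose $a\in A$ with $a_j\ge n$, $a_i\le0$ for $i\ne j$, and $\|a\|\le Cn$. Apply Lemma~\ref{luzin} to the image of the segment under $a$, and use $\phi=\alpha(-a)\circ\phi\circ a$. For the second claim, two indices together bound all the $X_i$ and $J^{-1}$.
\end{proof}

\subsection{Boxes and cluster sets}
For $x\in T$, let $\cX(x)$ be the set of $\xi\in M$ such that $(x,\xi)$ lies in the support of $(\Id\times\phi)_*\lambda$. These sets are non-empty and compact, they form a closed subset of $T\times M$, and $\cX(ax)=\alpha(a)\cX(x)$. At every point of almost every hyperplane, $\phi(x)\in\cX(x)$. We call $x$ a \emph{continuity point} if $\cX(x)$ is a single point, and a \emph{discontinuity point} otherwise. For $B\subset T$ put $\osc B=\diam\bigcup_{x\in B}\cX(x)$.

The use of boxes bounded by stable manifolds comes from \cite[Section 5]{KRH}.

\begin{lem}\label{box}
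For almost every sufficiently small box $Q$ disjoint from $F_0$,
\[
\osc(\operatorname{int}Q)\le C\diam\phi(\partial Q),
\]
with $C$ absolute. Almost every point of $T$ is a continuity point.
\end{lem}

\begin{proof}
The set $\hat Q=\pi^{-1}\pi(Q)\subset\R^m$ is a disjoint union of boxes on which $\pi$ is injective. By \eqref{inj}, $\Sigma=\phi(\partial Q)$ is a topologically embedded sphere. We may assume that its diameter is small. Then $\Sigma$ bounds a domain $D$ in a coordinate ball of comparable diameter, and $\mu_1(D)<1/2$.

On almost every line parallel to a coordinate axis, $\phi$ is continuous, and by \eqref{inj} it meets $\Sigma$ only at points of $\partial\hat Q$. So $1_D\circ\phi$ is almost everywhere constant on $Q$, and also on the connected set $\R^m\setminus\hat Q$. On the latter it is $0$, since $\mu_1(D)<1/2$. At a typical point of a face $P$ is a frame, so the image of the transverse line crosses $\Sigma$ transversally and enters $D$ on one side. Hence $1_D\circ\phi=1$ on $Q$. This proves the inequality.

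For the last claim, work in a large cube. For almost every $x$ there is $K$ such that each $x_j$ is a density point of the set of $c$ for which $\phi$ is $K$-Lipschitz on the slice $x_j=c$. Such an $x$ is interior to arbitrarily small boxes on whose faces $\phi$ is $K$-Lipschitz.
\end{proof}

\section{Growth of derivatives in singular directions}\label{s:growth}

\subsection{The subadditive cocycle}
Put
\[
\Phi(a,x)=\max_{\xi\in\cX(x)}\log\|D_\xi\alpha(a)\|.
\]
This function is defined for all $x\in T$ and is upper semicontinuous. For $t\in V$ let $[t]\in A$ be the integer part of $t$ with respect to a basis of $A$, so that $\|t-[t]\|\le R_0$ for some $R_0$. Put
\[
\Phi_x(t,t')=\Phi([t']-[t],[t]x).
\]
Then $\Phi_x(t,t'')\le\Phi_x(t,t')+\Phi_x(t',t'')$ and $|\Phi_x(t,t')|\le C(\|t'-t\|+1)$. Consequently, \emph{moving $t$ and $t'$ by at most $\ell$ changes $\Phi_x(t,t')$ by at most $C(\ell+1)$}, with $C$ absolute. We use this constantly.

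A \emph{root} is a vector $b=e_k-e_l\in V$ with $k\neq l$. A \emph{$b$-segment} is a segment $\sigma=[\sigma^-,\sigma^+]\subset V$ with $\sigma^+=\sigma^-+|\sigma|b$, where $|\sigma|\ge0$ is called its length. We write $\Phi_x(\sigma)=\Phi_x(\sigma^-,\sigma^+)$. For a finite invariant set $F\subset T$ let
\[
d_F(x)=\log^+\bigl(1/\dist(x,F)\bigr)\in[0,\infty],\qquad d_\emptyset=0.
\]
Note that $d_F(ax)\le d_F(x)+\|a\|$.

\begin{lem}\label{blocks}
Fix a root $b$ and a finite invariant set $F$. There are open sets $U_R\subset T$, with $\lambda(U_R)\to1$ as $R\to\infty$, such that every $b$-segment $\sigma$ of length $R$ with $[\sigma^-]x\in U_R$ satisfies
\[
\Phi_x(\sigma)<R+\sqrt R,\qquad d_F([\sigma^\pm]x)<\sqrt R.
\]
\end{lem}

\begin{proof}
By Lemma~\ref{box} and \eqref{frame}, almost everywhere
\[
\Phi(a,x)\le\max_i a_i+\log\|P(ax)\|+\log\|P(x)^{-1}\|.
\]
Let $U_R$ be the set where $\Phi(a,x)<R+\sqrt R$ and $d_F(x),d_F(ax)<\sqrt R$ for all $a\in A$ with $\|a-Rb\|\le2R_0$. The number of such $a$ is bounded, and each preserves $\lambda$.
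\end{proof}

We call such a segment a \emph{good block} for $x$.

\subsection{Pairs of orbits}

\begin{lem}\label{pair}
Let $U\subset T$ be open, let $j$ be an index, and let $E\ge1$, $\e>0$. There are a finite set $\Omega\subset A$ and $\delta>0$ with the following property. Suppose that $x\in T$, $u\in\R^m$ and $t^1,\dots,t^n\in V$ satisfy, for all $k$,
\[
E^{-1}\le|(t^ku)_j|\le E,\qquad |(t^ku)_i|\le\delta\quad(i\ne j).
\]
Then for some $a\in\Omega$,
\[
\#\{k:[t^k+a]x\in U\}+\#\{k:[t^k+a](x+u)\in U\}\ge(\lambda(U)-\e)n.
\]
\end{lem}

\begin{proof}
We average over $\Omega$, and absorb the rounding by changing $E$ and $\delta$. It is then enough to arrange that
\begin{equation}\label{avg}
\frac1{\#\Omega}\sum_{a\in\Omega}\bigl(1_U(ax)+1_U(a(x+u))\bigr)\ge\lambda(U)-\e
\end{equation}
whenever $E^{-1}\le|u_j|\le E$ and $|u_i|\le\delta$ for $i\ne j$.

Take a basis $g^1,\dots,g^{m-1}$ of $A$ with $g^1_j>0$. For positive integers $W,N$, let $\Omega(W,N)$ consist of the elements $a=\sum k_ig^i$ with $0\le a_j<Wg^1_j$ and $|k_i|\le N$ for $i\ge2$. These are F{\o}lner sets as $W,N\to\infty$. Since $g^2_j/g^1_j$ is irrational, the numbers $a_j$ equidistribute in $[0,Wg^1_j]$ as $N\to\infty$. By unique ergodicity, the curves $s\mapsto e^su_je_j$, $0\le s\le Wg^1_j$, equidistribute in $T$ as $W\to\infty$. So we can choose $N_W\to\infty$ and then $\delta_W>0$ such that the points $au$, $a\in\Omega(W,N_W)$, equidistribute in $T$ as $W\to\infty$, uniformly over the $u$ allowed by $E$ and $\delta_W$.

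Suppose that for every $W$ inequality \eqref{avg} fails for some such $x,u$. Let $\nu$ be a limit of the empirical measures of the pairs $(ax,a(x+u))$. It is an invariant measure on $T\times T$, the difference map sends it to $\lambda$, and
\[
\nu(U\times T)+\nu(T\times U)\le\lambda(U)-\e
\]
because $U$ is open. As $\lambda$ is ergodic, the difference map sends almost every ergodic component of $\nu$ to $\lambda$. Such a component has positive entropy, hence so does one of its marginals, and that marginal is $\lambda$. This contradicts the last inequality.
\end{proof}

\begin{lem}\label{face}
Let $p\in T$ be periodic, $b=e_k-e_l$, $j\notin\{k,l\}$, $E\ge1$ and $\e>0$. There is $C$ such that
\[
\Phi_{p+u}(\sigma)\le(1+\e)|\sigma|+C
\]
for every $u\in\R^m$ and every $b$-segment $\sigma$ on which $\|tu\|\le E$ and $|(tu)_j|\ge E^{-1}$.
\end{lem}

\begin{proof}
Take $U=U_R$ from Lemma~\ref{blocks}, with $F$ the orbit of $p$ and $R$ large. Apply Lemma~\ref{pair} with a small error to get $\Omega$ and $\delta<1$. Translate $\sigma$ by $\log(E/\delta)\sum_{i\ne j,k,l}(e_k-e_i)$, and remove pieces of bounded length from both ends. On what remains, all coordinates of $tu$ except the $j$-th are at most $\delta$ in absolute value.

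Cut this segment into blocks of length $R$, and use Lemma~\ref{pair} with $x=p$ at their initial points. The orbit of $p$ misses $U$. So after one more bounded translation, the proportion of blocks which are good for $p+u$ is as close to $1$ as we wish. Every other block contributes at most an absolute multiple of $R$.
\end{proof}

\subsection{Passing near a periodic point}
For the rest of this section $b=e_1-e_3$. Other roots are treated by renumbering.

A passage near a periodic point in the direction $b$ can be replaced by a detour in the directions $e_1-e_2$ and $e_2-e_3$. By Lemma~\ref{face} the detour costs $(2+\e)|\sigma|$. We need a rate strictly below $2$, and two lemmas prepare for this. The first is a standard way to compare matrix products along nearby orbits; compare \cite{Ka}.

\begin{lem}\label{pert}
Let $\gamma\ge0$, and suppose that $\|B_l\cdots B_{k+1}\|\le Ke^{\gamma(l-k)}$ for $0\le k\le l\le n$. If $\|B_k'-B_k\|\le\delta$ for all $k$ and $Kn\delta\le1$, then
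\[
\|B_l'\cdots B'_{k+1}-B_l\cdots B_{k+1}\|\le2K^2n\delta\, e^{\gamma(l-k)}.
\]
\end{lem}

\begin{proof}
Expand the product in the differences $B_i'-B_i$. The terms containing $q\ge1$ differences contribute at most $\binom nqK^{q+1}\delta^qe^{\gamma(l-k)}$.
\end{proof}

\begin{lem}\label{plane}
There is an absolute $\beta_0>0$ with the following property. Let $p$ be periodic, and let $\cK\subset\R^m$ be a compact set such that $(w_1,w_3)\ne(0,0)$ and $p+w\notin F_0$ for all $w\in\cK$. If $\rho$ is small enough, $w\in\cK$ and $|w_2|\le\rho$, then $\osc B(p+w,\rho)\le\rho^{\beta_0}$.
\end{lem}

\begin{proof}
By symmetry assume $|w_3|\ge c>0$. Put $q=C_0+1$ and
\[
\rho_1=\rho^{1/q^2},\qquad\rho_2=\rho=e^{-n},\qquad\rho_j=\rho^{1/q}\quad(j\ge3).
\]
We choose a box $Q$ whose two $j$-faces pass through points $z=p+w\pm se_j$ with $\rho_j<s<2\rho_j$. For $j\ne2$ we require $N_j(z)\le\rho_j^{-C_0}$, which Lemma~\ref{tame} permits. For $j=2$ we require $N_2(az)\le K$, where $a=[n(e_2-e_1)]$, which Lemma~\ref{luzin} permits.

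Let $y$ lie on a $2$-face. Lemma~\ref{face}, with $j=3$, applies to the segment from $n(e_2-e_1)$ to $0$. With \eqref{frame} it gives
\[
\|X_1(y)\|\le Ke^{a_1}e^{\Phi(-a,ay)}\le C\rho^{-\e}.
\]
Any point of a $j$-face, $j\ge3$, is joined to a $2$-face by a segment parallel to $e_2$. Its image has length at most $C\rho\rho_j^{-C_0}=C\rho_j$. Any point of a $2$-face is joined to both $1$-faces by segments parallel to $e_1$, whose images have length at most $C\rho_1\rho^{-\e}$. The image of a $1$-face has diameter at most $C\rho_3\rho_1^{-C_0}=C\rho_1$. So $\diam\phi(\partial Q)\le C\rho_1\rho^{-\e}$, and Lemma~\ref{box} gives the claim with $\beta_0=1/(2q^2)$.
\end{proof}

\begin{prop}\label{cusp}
There are absolute constants $\kappa\in(1,2)$ and $C_2$ as follows. For every periodic point $p$ there are $\delta_p\in(0,1)$ and $C_p$ such that, if $0<\|tu\|\le\delta_p$ on a $b$-segment $\sigma$, then
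\begin{equation}\label{cuspineq}
\Phi_{p+u}(\sigma)\le\kappa|\sigma|+C_2\Bigl(\log\frac1{\|\sigma^-u\|}+\log\frac1{\|\sigma^+u\|}\Bigr)+C_p.
\end{equation}
If $p$ is a continuity point, the logarithmic terms can be omitted, and $u=0$ is allowed.
\end{prop}

\begin{proof}
Choose $\delta_p$ so that the punctured $2e^{R_0}\delta_p$-neighborhoods of the points of the orbit of $p$ miss $F_0$.

\emph{A full passage.} Suppose first that $|(\sigma^-u)_3|=|(\sigma^+u)_1|=\delta_p$, and that $|\sigma|=2n$ is large. Put $t^*=\sigma^-+2n(e_1-e_2)$. Lemma~\ref{face} applies to $[\sigma^-,t^*]$ with $j=3$, to $[t^*,\sigma^+]$ with $j=1$, and to their subsegments. Let $t^-$ and $t^+$ be the midpoints of these two segments. Then $t^+-t^-=nb$ and
\begin{equation}\label{outer}
\Phi_{p+u}(\sigma)\le2(1+\e)n+\Phi_{p+u}(t^-,t^+)+C.
\end{equation}

Put $\eta=1/(4C_1)$, which we may assume is less than $1$. Consider the box of points $y=p+u'$ defined by
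\[
|(t^-(u'-u))_1|\le e^{-n-\eta n},\qquad |(t^-(u'-u))_i|\le e^{-\eta n}\quad(i\ge2).
\]
Its image under $[t^-]$ has sides $2$ and $3$ comparable to $e^{-\eta n}$. Its image under $[t^+]$ has sides $1$ and $2$ comparable to $e^{-\eta n}$. By Lemma~\ref{tame} we can choose $y$ with $\|P^{\pm1}\|\le Ce^{n/4}$ at both points $[t^\pm]y$. By \eqref{frame}, the derivative of $\alpha([t^+]-[t^-])$ at $\phi([t^-]y)$ then has norm at most $Ce^{3n/2}$.

On the broken line $t^-t^*t^+$ we have $|(tu)_2|\le e^{-n}$, $\max(|(tu)_1|,|(tu)_3|)=\delta_p$ and $\|t(u'-u)\|\le e^{-\eta n}$. So Lemma~\ref{plane} gives, for every $\xi\in\cX(p+u)$ and every $t$ on this line,
\[
\|\alpha([t])\xi-\phi([t]y)\|\le Ce^{-\beta_0\eta n}.
\]
Divide the broken line into $2\lceil n\rceil$ steps. By Lemma~\ref{face}, the derivatives along the orbit of $\xi$ satisfy the hypothesis of Lemma~\ref{pert} with $\gamma=1+\e$. Hence
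\[
\exp\Phi_{p+u}(t^-,t^+)\le Ce^{3n/2}+Cne^{(2+2\e-\theta\beta_0\eta)n}.
\]
Let $c_0=\min(1/2,\theta\beta_0\eta/2)$, and take $\e$ small compared with $c_0$. The right side is at most $Ce^{(2-c_0)n}$. So \eqref{outer} gives $\Phi_{p+u}(\sigma)\le\kappa|\sigma|+C$ with $\kappa=2-c_0/4$.

\emph{The general case.} Let $D$ be the sum of the two logarithms in \eqref{cuspineq}. If $|\sigma|\le D$, the claim is trivial for large $C_2$. If $v=|(\sigma^-u)_j|\ge e^{-D}$ for some $j\ne1,3$, translate $\sigma$ by $\log(1/v)(e_j-e_1)$ and apply Lemma~\ref{face}.

In the remaining case, $\|\sigma^-u\|$ is attained at the first or third coordinate. It is not attained at the first, since that coordinate grows by $e^{|\sigma|}>e^D$ and stays below $1$. Likewise $\|\sigma^+u\|$ is attained at the first coordinate. So prolonging $\sigma$ by at most $D$ makes it a full passage.

\emph{Continuity points.} Suppose $\cX(p)=\{\xi\}$. Given $R$, choose $a\in A$ fixing $p$, with $a_2<0$ and $\|a-Rb\|\le C$. Here and below $C$ does not depend on $R$. For $\xi'\in\cX(p+e_2)$ we have $\alpha(ka)\xi'\to\xi$. A product of invertible matrices converging to an invertible matrix grows at the rate of the spectral radius of the limit. So $\frac1k\log\|D_{\xi'}\alpha(ka)\|$ and $\frac1k\Phi(ka,p)$ have the same limit.

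By Lemma~\ref{face} for $p+e_2$ and the segment $[0,kRb]$, this limit is at most $R+C$. Take $R$ large, then $k$ large, and put $R'=kR$. Since $p$ is periodic, we get $\Phi_p(t,t+R'b)<\kappa R'$ for all $t$. These inequalities involve only finitely many values of $\Phi$. By upper semicontinuity they persist for $p+u$ when $\|tu\|$ is small. Now decrease $\delta_p$ and cut $\sigma$ into blocks of length $R'$.
\end{proof}

\subsection{The global estimate}

\begin{prop}\label{global}
There are $\gamma<2$, a finite invariant set $F\subset T$ of discontinuity points, and a constant $C$, such that for every $x\in T$ and every $b$-segment $\sigma$,
\begin{equation}\label{I}
\Phi_x(\sigma)\le\gamma|\sigma|+w_x(\sigma^-)+w_x(\sigma^+),\qquad\text{where}\quad w_x(t)=C_2\,d_F([t]x)+C.
\end{equation}
\end{prop}

\begin{proof}
Call a number $\gamma$ \emph{attainable} if \eqref{I} holds for some such $F$ and $C$. Large numbers are attainable, with $F=\emptyset$. Put $\eta=(2-\kappa)/3$. We show that if $\gamma\ge\kappa+2\eta$ is attainable, then so is $\gamma-\tau$, where $\tau>0$ is absolute. The proposition follows after finitely many steps. So fix such a $\gamma$, with its $F$ and $w_x$.

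\emph{Step 1: savings.} Define the \emph{saving} of a $b$-segment by
\[
S_x(\sigma)=\gamma|\sigma|-\Phi_x(\sigma)-w_x(\sigma^-)-w_x(\sigma^+).
\]
It is lower semicontinuous in $x$, and
\begin{equation}\label{shift}
S_x(\sigma+v)\ge S_x(\sigma)-C_3(\|v\|+1)\qquad(v\in V).
\end{equation}
Here $C_3$ does not depend on $\gamma$, $F$ or $C$. If $\sigma_1,\dots,\sigma_k$ are non-overlapping subsegments of $\sigma$, then \eqref{I}, applied to the gaps between them, gives
\begin{equation}\label{save}
\Phi_x(\sigma)\le\gamma|\sigma|-\sum_iS_x(\sigma_i)+w_x(\sigma^-)+w_x(\sigma^+).
\end{equation}

Say that $x$ \emph{saves at scale $\ell$} if $S_x(\sigma)>\eta\ell/4$ for some $b$-segment $\sigma$ in the ball $B(0,2\ell)\subset V$. This is an open condition on $x$. Put $\ell_0=\max(R_0,16C_3/\eta)$, and let $Y\subset T$ be the compact set of points which save at no scale $\ell\ge\ell_0$.

\emph{Step 2: $Y$ lies in finitely many compact pieces of $2$-hyperplanes.} Choose $R$ in Lemma~\ref{blocks} so large that $\lambda(U_R)>0.9$ and every good block has saving at least $\eta R$. This is possible since $\gamma\ge1+2\eta$.

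Let $x\in T$, let $u$ be very small with $u_2\ne0$, and put $\ell=\log(1/|u_2|)$. The segment from $\ell(e_2-e_1)$ to $\ell(e_2-e_3)$ is a $b$-segment of length $\ell$. On it $|(tu)_2|=1$, and all other coordinates of $tu$ are at most $\|u\|$ in absolute value. Cut it into blocks of length $R$. By Lemma~\ref{pair}, after a bounded translation at least $0.4\lfloor\ell/R\rfloor$ blocks are good for one and the same point $x'\in\{x,x+u\}$.

Let $\sigma$ run from the beginning of the first of these blocks to the end of the last. The weights $w_{x'}(\sigma^\pm)$ are bounded independently of $u$. So \eqref{save} gives $S_{x'}(\sigma)\ge0.4\eta\ell-C'$, with $C'$ independent of $x$ and $u$. Thus $x'$ saves at scale $\ell$ if $\|u\|$ is small enough. In other words, two sufficiently close points of $Y$ have the same second coordinate. The claim follows by compactness.

\emph{Step 3: frequency of saving points.} A hyperplane contains at most one periodic point, since it is contracted by an element of $A$. Let $F'$ be the finite set formed by $F$ and the orbits of the periodic points of $Y$. A non-atomic invariant measure gives zero mass to a compact piece of a hyperplane, again by contraction, and atoms of invariant probability measures are periodic. Hence $\nu(Y\setminus F')=0$ for every invariant probability measure $\nu$.

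Let $\cN$ be a small open neighborhood of $F'$, to be specified in Step 5. Let $G(\ell_1)$ be the union of $\cN$ and the set of points that save at some scale in $[\ell_0,\ell_1]$. These open sets increase with $\ell_1$ to a set of full measure for every $\nu$. The space of invariant measures is compact, so we can fix $\ell_1$ with $\nu(G(\ell_1))>0.9$ for all $\nu$.

For a $b$-segment $\sigma$ with $|\sigma|\ge W$, consider the cylinder
\[
\cZ=\sigma+\{v\in V:\ v\perp b,\ \|v\|\le W\}.
\]
If $W$ is large enough, then for all $x$ and $\sigma$ the proportion of $t\in\cZ$ with $[t]x\in G(\ell_1)$ exceeds $0.8$. Otherwise a limit of empirical measures, which is invariant, would violate the choice of $\ell_1$.

The additive constant in the new inequality \eqref{I} may depend on $W$. So segments shorter than $W$ can be ignored, and it suffices to prove the inequality for \emph{one} of the translates $\sigma+v$ which fill $\cZ$. There are two cases.

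\emph{Step 4: for a proportion at least $0.4$ of $t\in\cZ$, the point $[t]x$ saves at a scale $\ell(t)\in[\ell_0,\ell_1]$.} Take $W$ much larger than $\ell_1$. By the Vitali covering lemma, there are disjoint balls $B([t],3\ell(t))\subset\cZ$ which fill an absolute proportion of $\cZ$.

Consider one of them, and write $\ell=\ell(t)$. The ball $B([t],2\ell)$ contains a segment with saving $S_x>\eta\ell/4$. By \eqref{shift}, its translates by vectors of norm at most $c\ell$ have saving at least $\eta\ell/8$ and stay in $B([t],3\ell)$. Here $c=\min(1/2,\eta/(16C_3))$. The lines parallel to $b$ carrying such translates have transverse measure comparable to $\ell^{m-2}$. So the saving obtained in this ball, integrated over the lines, is at least an absolute multiple of the volume of the ball.

Summing over the balls, we find a translate $\sigma+v$ containing disjoint segments with total saving at least $\tau_1|\sigma|$, where $\tau_1>0$ is absolute. Now \eqref{save} gives \eqref{I} for this translate, with $\gamma-\tau_1$ in place of $\gamma$.

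\emph{Step 5: $[t]x\in\cN$ for a proportion at least $0.4$ of $t\in\cZ$.} The same then holds on some translate $\sigma'=\sigma+v$. Let $F''\supset F$ be the set of discontinuity points in $F'$. We may assume $x\notin F''$, since otherwise $d_{F''}(x)=\infty$.

The jumps of $[t]$ are bounded. So we can fix $\delta'>0$, independently of $\cN$, with the following property. On the closure of any interval where $\dist([t]x,F')<\delta'$, one can write $x=p+u$ with $p\in F'$, $\|tu\|\le\delta_p$ and $\dist([t]x,F')=\|[t]u\|$. Call a maximal such interval in $\sigma'$ a \emph{passage} if it contains a $t$ with $[t]x\in\cN$. The passages have total length at least $0.4|\sigma|$. Each is as long as we wish if $\cN$ is small and $W$ is large.

Apply Proposition~\ref{cusp} to the passages $\sigma_i$, and \eqref{I} to the non-empty gaps. At a division point interior to $\sigma'$, the distance from $[t]x$ to $F'$ is comparable to $\delta'$. Each end of $\sigma'$ occurs in just one piece. Therefore
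\[
\Phi_x(\sigma')\le\gamma|\sigma|-\sum_i\bigl(2\eta|\sigma_i|-C'\bigr)+C_2\sum_\pm d_{F''}([\sigma'^\pm]x)+C',
\]
with $C'$ independent of $\cN$ and $W$. Choose $\cN$, and then $W$, so that every passage has length at least $C'/\eta$. This gives \eqref{I} with $\gamma-0.4\eta$ and $F''$.

In both cases \eqref{I} holds with the set $F''$ and the rate $\gamma-\min(\tau_1,0.4\eta)$.
\end{proof}

\section{H\"older continuity and differentiability}\label{s:C1}

\subsection{H\"older continuity}
From now on $F\subset T$ is the union of $F_0$ and the finite sets given by Proposition~\ref{global} for all the roots. We take one $\gamma\in(1,2)$ for all of them and put $\beta=2-\gamma$. The letter $\cK$ denotes a compact subset of $T\setminus F$, and constants may depend on it. A function is called \emph{H\"older} if it agrees almost everywhere with a function which is locally H\"older on $T\setminus F$, with a fixed exponent.

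\begin{prop}\label{holder}
The map $\phi$ is H\"older with exponent $\beta$.
\end{prop}

\begin{proof}
Let $x\in\cK$, and let $\rho=e^{-n}$ be small. Choose a box whose $j$-faces pass through points $z=x\pm se_j$ with $\rho<s<2\rho$. By Lemma~\ref{luzin}, applied to $N_j+d_F$, we may require
\[
N_j(az)+d_F(az)\le K\qquad\text{for all }a=[n(e_j-e_i)],\quad i\ne j.
\]
The image of the face under such an $a$ has diameter $O(\rho)$. So for $y$ on the face, both $d_F(y)$ and $d_F(ay)$ are bounded. By \eqref{frame} and \eqref{I},
\[
\|X_i(y)\|\le Ke^{a_i}e^{\Phi(-a,ay)}\le Ce^{(\gamma-1)n}.
\]
Lemma~\ref{box} gives $\osc B(x,\rho)\le C\rho^{2-\gamma}$.
\end{proof}

We now take $\phi$ to be continuous on $T\setminus F$. Note that $F$ consists exactly of $F_0$ and the discontinuity points.

\subsection{Paths that avoid the finite set}
A \emph{$j$-path} is a sequence $a^k=[t^k]$ with $a^0=0$, in which each step $t^{k+1}-t^k$ is one of the roots $e_j-e_i$. Up to bounded factors, $a^k$ expands the $j$-th coordinate by $e^k$ and does not expand the others.

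\begin{lem}\label{paths}
For each $\cK$ there are a compact set $\cK'\subset T\setminus F$ and $c>0$ with the following property. For every $x\in\cK$ and every $j$ there is an infinite $j$-path such that $a^ky\in\cK'$ for $0\le k\le n$, whenever $\|y-x\|\le c$ and $|y_j-x_j|\le ce^{-n}$.
\end{lem}

\begin{proof}
Fix a small $\delta$ and start at $t^0=0$. If $\dist(a^kx,F)\ge\delta$, take any step. Otherwise write $x=p+u$ with $p\in F$ and $\|a^ku\|<\delta$, and let $\|t^ku\|$ be attained at the index $l$. Since $m\ge3$, we can take the step $e_j-e_i$ with $i\ne j,l$. Then $\|t^{k+1}u\|\ge\|t^ku\|$. So this norm does not decrease during a stay near $F$, and $\dist(a^kx,F)$ is bounded below. The claim for nearby $y$ follows.
\end{proof}

Let $Q$ be a small box meeting $\cK$, with $j$-th side $\rho$. By \emph{the $j$-path of $Q$} we mean the first $\lfloor\log(c/\rho)\rfloor$ steps of such a path for a point of $Q\cap\cK$. It keeps $Q$ in $\cK'$ and stretches the $j$-th side to a length bounded below. So Lemma~\ref{luzin} applies to the last image of $Q$.

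\begin{lem}\label{sharp}
For each $\cK$ and $\e>0$ there is $C$ such that
\[
\|D_{\phi(x)}\alpha(a^n)\|\le Ce^{(1+\e)n}
\]
for every $j$-path and every $x$ with $a^kx\in\cK$ for $0\le k\le n$.
\end{lem}

\begin{proof}
Let $g$ be the upper exponential growth rate of the supremum of the left side, and suppose that $g>1$. Put $\eta'=\min(1,(g-1)/2)$, and choose $\eta,\e>0$ with
\[
(C_0+C_1+1)\eta<\theta\beta\eta',\qquad3\e<\theta\beta\eta.
\]
Write $B(y)=D_{\phi(y)}\alpha(a^n)$. There are a path and a point $x$, with $n$ arbitrarily large, such that $\|B(x)\|\ge e^{(g-\e)n}$. Along each subpath of length $k$, the derivative at the corresponding image of $\phi(x)$ has norm at most $Ce^{(g+\e)k}$.

Let $y$ satisfy $|y_j-x_j|\le e^{-n-\eta n}$ and $\|y-x\|\le e^{-\eta n}$. Then $\|\phi(a^ky)-\phi(a^kx)\|\le Ce^{-\beta\eta n}$ for all $k\le n$. By Lemma~\ref{pert}, $\|B(y)\|\ge\frac12e^{(g-\e)n}$, and the bound along subpaths also holds at $y$. By Lemma~\ref{tame} we can choose $y$ with $N_l(y)\le e^{C_0\eta n}$ for all $l\ne j$. Then $\|P(y)^{-1}\|\le e^{C_1\eta n}$, so for some $i$
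\begin{equation}\label{signal}
\|B(y)X_i(y)\|\ge ce^{(g-\e-C_1\eta)n}.
\end{equation}

Let $y'=y+se_i$ with $0\le s\le e^{-n-\eta'n}$. This segment lies in the $l$-hyperplane of $y$ for an index $l\ne i,j$. Lemma~\ref{pert} and the bound on $N_l(y)$ give
\[
\|B(y')X_i(y')-B(y)X_i(y)\|\le Cn\,e^{(g+\e+C_0\eta-\theta\beta\eta')n},
\]
which is negligible compared with \eqref{signal}. But $B(y')X_i(y')$ is the velocity of the curve $s\mapsto\phi(a^ny')$. So the Euclidean distance between the ends of this curve is at least $ce^{(g-1-\eta'-\e-C_1\eta)n}$. This tends to infinity, whereas $M$ is bounded.
\end{proof}

\subsection{Cohomological equations}
We use a criterion of Campanato type, and a version of Liv\v sic's regularity argument adapted to the paths above.

\begin{lem}\label{camp}
Let $f$ be measurable and $\vartheta>0$. Suppose that, for each $\cK$, every small cube $Q$ meeting $\cK$ has a subset of relative measure greater than $1-2^{-m-2}$ on which the essential oscillation of $f$ is at most $C(\diam Q)^\vartheta$. Then $f$ is H\"older.
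\end{lem}

\begin{proof}
The subsets for a cube and for a subcube of half the side overlap in positive measure. So the essential values of $f$ on the subsets for the cubes of side $2^{-k}$ centered at $x$ converge, at rate $2^{-k\vartheta}$. The limit is $f(x)$ at points of approximate continuity. Two nearby points are compared through one cube of comparable size containing both.
\end{proof}

\begin{lem}\label{livsic}
Let $f:T\to\R$ be measurable and $\psi:V\to\R$ linear. Suppose that $f-e^{\psi(a)}f\circ a$ is H\"older for every $a\in A$. Call an index $j$ \emph{admissible} if $\psi(e_j-e_i)\le0$ for all $i\ne j$, and $f$ is locally H\"older, with a fixed exponent, on almost every $j$-hyperplane. Then $f$ is H\"older in each of the following cases:
\begin{enumerate}
\item two indices are admissible;
\item one index is admissible, and for it the inequalities are strict.
\end{enumerate}
\end{lem}

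\begin{proof}
Let $Q$ be a cube of small side $\rho$ meeting $\cK$. Let $j$ be admissible, and let $a^0,\dots,a^n$ be the $j$-path of $Q$. Then
\[
f(y)=\sum_{k<n}e^{\psi(a^k)}q_k(a^ky)+e^{\psi(a^n)}f(a^ny),
\]
where the $q_k$ belong to a finite family of H\"older functions. By Lemma~\ref{luzin}, for most $y\in Q$ the H\"older norm of $f$ on the unit ball about $a^ny$ in its $j$-hyperplane is at most $K$. Let $\vartheta>0$ be a sufficiently small exponent.

In case (2), $\psi(a^k)\le C-2\vartheta k$. For two such points $y,y'$ we get
\[
|f(y)-f(y')|\le C\sum_{k<n}e^{-2\vartheta k}(e^k\rho)^\vartheta+Ce^{-2\vartheta n}\le C\rho^\vartheta.
\]

In case (1), the weights are bounded and the path does not expand $j$-hyperplanes. So the oscillation of $f$ on the $j$-slice of $Q$ through such a $y$ is at most $C(n+1)\rho^\vartheta\le C\rho^{\vartheta/2}$. This holds for two indices $j,j'$, and the $j$-slice through $y$ meets the $j'$-slice through $y'$.

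In both cases Lemma~\ref{camp} applies.
\end{proof}

\subsection{The first derivative}

\begin{prop}\label{C1}
The frame $P$ is H\"older, and $\phi$ is a local $C^1$ diffeomorphism on $T\setminus F$.
\end{prop}

\begin{proof}
\emph{Subexponential bounds.} By Proposition~\ref{holder}, $\log J\circ a-\log J$ is H\"older. Lemmas \ref{jac} and \ref{livsic}(1), with $\psi=0$, show that $\log J$ is H\"older.

Let $Q$ be a small box meeting $\cK$, with all sides at least $e^{-2n}$, and let $a$ be the end of its $j$-path. By \eqref{frame},
\begin{equation}\label{coframe}
\omega_j(y)=e^{-a_j}\,\omega_j(ay)\circ D_{\phi(y)}\alpha(a).
\end{equation}
We have $\|\omega_j\|\le CN_j^m$, so $\omega_j(ay)$ is bounded for most $y\in Q$. Lemma~\ref{sharp} then bounds $\omega_j(y)$ subexponentially. This holds for all $j$, and $\|P\|\le CJ\|P^{-1}\|^{m-1}$. Therefore, for every $\e>0$,
\begin{equation}\label{subexp}
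\|P(y)^{\pm1}\|\le Ce^{\e n}\qquad\text{for most }y\in Q.
\end{equation}

\emph{Directions.} Let $Q$ be a cube of side $e^{-n}$ meeting $\cK$. For each $j$, let $a$ be the element of its $j$-path with index $\lfloor\zeta n\rfloor$. If the absolute constant $\zeta>0$ is small, the oscillation of $D\alpha(a)$ on $\phi(Q)$ is bounded, and \eqref{subexp} applies to both $Q$ and $aQ$. Take $y,y'\in Q$ at which all these bounds hold. For $i\ne j$, formulas \eqref{coframe} and \eqref{frame} give
\[
|\omega_j(y')X_i(y)|\le Ce^{-a_j}\|\omega_j(ay')\|\bigl(e^{a_i}\|X_i(ay)\|+\|X_i(y)\|\bigr)\le Ce^{(2\e-\zeta)n}.
\]
Project $X_i(y)$ to $T_{\phi(y')}M$ and expand it in the frame $P(y')$. It follows that the angle between the lines $\R X_i(y)$ and $\R X_i(y')$ is at most $C(e^{(4\e-\zeta)n}+e^{-\beta n})$. By Lemma~\ref{camp}, the line field $\R X_i$ is H\"older.

\emph{Lengths and signs.} Put $f=\log\|X_i\|$. By \eqref{frame}, $f\circ a-f$ is now H\"older. Every $j\ne i$ is admissible for $\psi=0$, so $f$ is H\"older by Lemma~\ref{livsic}(1). Thus in a small cube $X_i$ agrees up to sign with a non-vanishing H\"older field. The sign is constant on almost every $j$-slice for two values of $j$, hence it is almost everywhere constant. So $X_i$ is H\"older.

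The continuous map $\phi$ has derivative $X_i$ along almost every line parallel to $e_i$, and by continuity along all of them. Hence $\phi$ is $C^1$, with Jacobian $J>0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:end}

Fix an index $l$ and an integer $1\le k<r$, and put $Z=\partial_l^k\phi$. This derivative is defined on almost every $j$-hyperplane with $j\ne l$. Differentiating the conjugacy equation gives
\begin{equation}\label{higher}
e^{ka_l}Z(ax)=D_{\phi(x)}\alpha(a)Z(x)+q_a(x).
\end{equation}
Here $q_a$ is a polynomial in the $\partial_l^{k'}\phi$, $1\le k'<k$, and in the derivatives of $\alpha(a)$ of order at most $k$ at $\phi(x)$. For $a=0$, equation \eqref{higher} says that $q_0$ is the component of $Z$ normal to $M$.

Put $\psi_i(t)=kt_l-t_i$. If $i\ne l$, then $\psi_i$ is strictly negative on the steps of $i$-paths. The functional $\psi_l$ is non-positive on the steps of $j$-paths for every $j\ne l$.

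\begin{lem}\label{pure}
The derivative $\partial_l^k\phi$ exists everywhere on $T\setminus F$ and is H\"older.
\end{lem}

\begin{proof}
The case $k=1$ is Proposition~\ref{C1}. Assume the claim for lower orders, so that the $q_a$ are H\"older. The $\omega_i$ are H\"older as well. Put $f_i=\omega_i(Z)$. By \eqref{higher} and \eqref{coframe}, $f_i-e^{\psi_i(a)}f_i\circ a$ is H\"older. Almost every $j$-hyperplane, $j\ne l$, misses $F$, and $f_i$ is locally H\"older on it. So $f_i$ is H\"older, by Lemma~\ref{livsic}(2) if $i\ne l$ and by Lemma~\ref{livsic}(1) if $i=l$. Hence $Z=q_0+\sum f_iX_i$ is H\"older. We pass from almost every line to every line by continuity.
\end{proof}

\begin{lem}\label{exponent}
Let $0<\vartheta<1$ and $k+\vartheta<r$. For $x\in\cK$ and small $s>0$,
\[
\|Z(x+se_l)-Z(x)\|\le Cs^\vartheta\log(1/s).
\]
\end{lem}

\begin{proof}
By Lemma~\ref{pure} there is a cube $Q\ni x$, whose side is a fixed power of $s$, such that $Z$ oscillates by at most $s$ on $Q$ and on $Q+se_l$. So it suffices to prove the estimate at one point $y\in Q$.

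For each $i$, let $j=i$ if $i\ne l$, and let $j$ be any index other than $l$ if $i=l$. Let $a^0,\dots,a^n$ be the $j$-path of $Q$, so that $n\le C\log(1/s)$. The points $a^py$ and $a^p(y+se_l)$ stay in $\cK'$, and they differ by at most $Cs$ in the direction $e_l$. Put
\[
g_p=\omega_i(a^py)\bigl(Z(a^p(y+se_l))-Z(a^py)\bigr).
\]
On compact sets $Z$ is bounded, and the lower derivatives of $\phi$ are Lipschitz along $e_l$. So the coefficients in \eqref{higher} are $\vartheta$-H\"older along $e_l$, and
\[
|g_p-e^{\psi_i(a^{p+1}-a^p)}g_{p+1}|\le Cs^\vartheta.
\]
The weights $e^{\psi_i(a^p)}$ are bounded, so $|g_0|\le Cns^\vartheta+C|g_n|$. Apply Lemma~\ref{luzin} to the $C^{k+\vartheta}$ norm of $\phi$ on unit balls in $j$-hyperplanes. It gives $|g_n|\le Cs^\vartheta$ for most $y$, simultaneously for all $i$. This bounds the tangential part of $Z(y+se_l)-Z(y)$. The normal part is $O(s^\vartheta)$, by \eqref{higher} with $a=0$.
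\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $1<s<r$ be a non-integer. By Lemmas \ref{pure} and \ref{exponent}, the restrictions of $\phi$ to the coordinate lines are $C^s$, locally uniformly on $T\setminus F$. Journ\'e's lemma \cite{J} says that a function which is uniformly $C^s$ along two transverse foliations with uniformly smooth leaves is $C^s$. Applying it successively to the coordinate foliations, we find that $\phi$ is $C^s$ on $T\setminus F$.

Thus $h^{-1}$ agrees almost everywhere with a local $C^{r-}$ diffeomorphism on $L\setminus\pi(F)$. It is injective almost everywhere, hence injective. The finite set $\pi(F)$ consists of the singular points and the discontinuity points. So it is invariant under all of $\Gamma$ and satisfies (3); this is the set $F$ of the theorem.

Let $O_1$ be the image of $L\setminus\pi(F)$, and let $h_1$ be the inverse diffeomorphism. The conjugacy equation for $\Gamma$ holds almost everywhere, hence everywhere. Choose $g_i\in\Z^{m-1}$ with $\alpha(g_i)_*\mu_1=\mu_i$, and put $O_i=\alpha(g_i)O_1$ and $h_i=h_1\circ\alpha(-g_i)$. Each $\mu_i$ is carried by $O_i$ and is equivalent to volume there. Since the $\mu_i$ are mutually singular, the open sets $O_i$ are disjoint.
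\end{proof}

\end{document}
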